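\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Apl}{A_{PL}}

\begin{document}
\title{Embeddings up to rational homotopy in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every simply connected finite complex of dimension $k$ has the rational homotopy type of a subpolyhedron of $\R^{k+3}$. This was previously known for two-cones. We also show that codimension three is optimal, and that a simply connected closed manifold is rationally equivalent to a smooth closed submanifold of codimension two in Euclidean space if and only if its signature vanishes.
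\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a simply connected finite CW complex of dimension $k$. One says that $X$ \emph{embeds up to homotopy} in $\R^n$ if it is homotopy equivalent to a compact subpolyhedron of $\R^n$, and one calls $n-k$ the \emph{codimension}. By a theorem of Stallings and Wall \cite{WallThick}, such an embedding exists if $n-k\geq 3$ and $X$ is $(2k-n)$-connected. No fixed codimension works for all $X$. For example, if $r$ is a power of two, then the Steenrod squares force the codimension to be at least $2r-2$ for $X=\mathbb{CP}^r$, cf.\ \cite{Thom}.

Obstructions of this kind are torsion. It is hence natural to ask whether there are rational obstructions as well, that is, to ask for the smallest $n$ such that some subpolyhedron of $\R^n$ has the \emph{rational} homotopy type of $X$.

There are two lines of previous work. Connolly and Williams \cite{ConnollyWilliams} and Klein \cite{Klein} reduced the embedding problem to stable homotopy theory, under the assumption that the connectivity of $X$ is at least $\max(\frac12(2k-n),3k-2n+2)$. Klein showed that in this range the problem is 2-local. On the other hand, Lambrechts, Stanley and Vandembroucq \cite{LSV} proved that there are no rational obstructions in codimension three if $X$ is a \emph{two-cone}, i.e., the cofiber of a map between two suspensions. This needs no further connectivity, but it excludes for example every space with a non-zero triple cup product. To our knowledge the general case has remained open.

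In this paper we settle the general case. Codimension three always suffices, and codimension two does not.

\subsection{Results}
Homology and cohomology have rational coefficients unless indicated otherwise.

\begin{thm}\label{thm:main}
Let $X$ be a simply connected finite CW complex such that $H_j(X)=0$ for $j>k$, and let $n\geq k+3$. Then there is a simply connected compact smooth submanifold $N\subset \R^n$ of codimension zero that has the rational homotopy type of $X$ and torsion-free integral homology. Furthermore, $N$ deformation retracts onto a subpolyhedron of dimension at most $k$.
\end{thm}

The bound cannot be improved, not even if one allows an arbitrary ambient manifold.

\begin{thm}\label{thm:sharp}
For every $k\geq 30$ there is a simply connected finite CW complex $X$ of dimension $k$ such that no compact orientable manifold of dimension at most $k+2$, with or without boundary, has the same Sullivan minimal model as $X$. In particular, no compact subpolyhedron of $\R^{k+2}$ has the rational homotopy type of $X$.
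\end{thm}

We have not tried to optimize the number 30.

Theorem \ref{thm:main} is a consequence of a realization theorem in which the boundary and the complement are prescribed as well. We call a diagram $X\leftarrow P\to Y$ of simply connected spaces a \emph{rational splitting of $S^{m+1}$} if
\begin{itemize}
\item $H^\bullet(P)$ is a Poincar\'e duality algebra of dimension $m$,
\item $H_j(X)=H_j(Y)=0$ for $j\geq m$, and
\item $H_j(P)\to H_j(X)\oplus H_j(Y)$ is an isomorphism for $0<j<m$.
\end{itemize}
A simply connected closed hypersurface of $S^{m+1}$ and its two sides form such a diagram. Rationally there are no other examples.

\begin{thm}\label{thm:splitting}
Let $X\leftarrow P\to Y$ be a rational splitting of $S^{m+1}$, with $m\geq 5$. Then there is a decomposition $S^{m+1}=N\cup_M N'$ of the standard sphere along a smooth closed hypersurface $M$ such that the diagram $N\leftarrow M\to N'$ is rationally equivalent to $X\leftarrow P\to Y$. The manifolds $M$, $N$ and $N'$ are simply connected and have torsion-free integral homology.
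\end{thm}

In particular, the classical Mayer--Vietoris condition on the cohomology of a hypersurface (cf.\ \cite{Thom}) is rationally sufficient.

\begin{cor}\label{cor:hypersurface}
Let $H$ be a Poincar\'e duality algebra over $\Q$ of dimension $m\geq 5$ with $H^0=\Q$ and $H^1=0$. Then $H$ is the cohomology of a smooth closed hypersurface in $\R^{m+1}$ if and only if it has graded subalgebras $A$ and $D$ such that $A^m=D^m=0$ and $H^j=A^j\oplus D^j$ for $0<j<m$.
\end{cor}

For example, no hypersurface of $\R^7$ has the cohomology of $\mathbb{CP}^3$. In codimension two the only remaining obstruction for closed manifolds is the signature, in contrast to Theorem \ref{thm:sharp}.

\begin{thm}\label{thm:codim 2}
A simply connected closed manifold of dimension $m\geq 5$ has the rational homotopy type of a simply connected smooth closed submanifold of $\R^{m+2}$ if and only if its signature is zero. In this case the submanifold can be chosen to have torsion-free integral homology.
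\end{thm}

The condition is empty unless $4$ divides $m$. Theorems \ref{thm:splitting} and \ref{thm:codim 2} can be seen as embedded versions of the realization theorem of Sullivan \cite{Sullivan} and Barge \cite{Barge}.

\begin{rem}
Let us indicate where the difficulty lies. It is easy to write down a rational splitting with a given $X$. The problem is to realize it in the actual sphere, and not only in a rational homology sphere. The usual way of realizing a rational homotopy type by a finite complex is to replace the attaching maps by multiples. For the top cell of $P$ this destroys Poincar\'e duality over $\Z$. Instead, we place $P$ in a polynomial family $P_t$ in which the Poincar\'e pairing is constant, and such that $P_0$ is a connected sum of products of spheres. In terms of simplicial nilpotent groups, integrality of $P_t$ means that finitely many polynomials in $t$ take integer values. They do so at $t=0$, and hence at every sufficiently divisible $t$.
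\end{rem}

\subsection*{Structure of the paper}
Section \ref{sec:background} recalls the results we use from homotopy theory and surgery. The family $P_t$ is constructed in Section \ref{sec:integral}. Theorems \ref{thm:main} and \ref{thm:splitting} and Corollary \ref{cor:hypersurface} are then deduced in Section \ref{sec:proof main}, and Theorem \ref{thm:codim 2} in Section \ref{sec:codim 2}. Section \ref{sec:sharp} contains the proof of Theorem \ref{thm:sharp} and can be read independently.

\section{Background and notation}\label{sec:background}
\subsection{Nilpotent groups}
We write $\Gamma_s$ for the $s$-th term of the lower central series of a group or Lie algebra, so that $\Gamma_2$ is the commutator subgroup or subalgebra. A nilpotent or complete Lie algebra over $\Q$ is also regarded as a group, by the Baker--Campbell--Hausdorff formula.

Let $\fn$ be a finitely generated free Lie algebra over $\Q$ modulo $\Gamma_s$. Let $G\subset \fn$ be the subgroup generated by a family of elements that projects to a basis of $\fn/\Gamma_2\fn$. Then $G$ is the free group on this family modulo $\Gamma_s$, and $\fn$ is its Malcev completion, see \cite{Hall} and \cite[Appendix A]{Quillen}.

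We say that a statement holds for \emph{sufficiently divisible} $t$ if it holds for all integer multiples $t$ of some positive integer.

\begin{lemma}\label{lem:divisible}
Let $G\subset \fn$ be as above and let $u\in \fn[t]$ be a polynomial with $u(0)\in G$. Then $u(t)\in G$ for sufficiently divisible $t$.
\end{lemma}
\begin{proof}
Let $g_1,\dots,g_p$ be a Malcev basis of $G$. The map $\Q^p\to \fn$, $(a_i)\mapsto g_1^{a_1}\cdots g_p^{a_p}$, is a polynomial bijection with polynomial inverse, and it sends $\Z^p$ onto $G$. The coordinates of $u$ are hence rational polynomials in $t$ with integer constant terms.
\end{proof}

\subsection{Simplicial groups}
All simplicial groups and simplicial Lie algebras are trivial in degree zero. We denote by $\cN_qG=\bigcap_{j>0}\ker\partial_j$ the Moore complex, with differential $\partial_0$, and by $BG$ the classifying space. There is a natural map
\begin{equation}\label{equ:ab}
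\tilde H_{j+1}(BG;\Z)\to \pi_j(G/\Gamma_2G),
\end{equation}
whose composition with the Hurewicz map is induced by $G\to G/\Gamma_2G$. It is an isomorphism if $G$ is free. Every simply connected space of finite type is equivalent to $BF$, for a free simplicial group $F$ that is finitely generated in each degree. Every map $BF\to BG$ is then homotopic to one induced by a homomorphism. We refer to Kan \cite{Kan1,Kan2} for these facts.

Until the end of Section \ref{sec:codim 2} we fix $m\geq 5$ and set
\[
c=m+2,\qquad s=2^{c+1}.
\]
By the connectivity theorem of Curtis \cite{Curtis}, $\Gamma_sF$ is $c$-connected for every free simplicial group $F$ as above. Note that maps from complexes of dimension $\leq m$ lift along $c$-connected maps, uniquely up to homotopy.

\subsection{Lie models}\label{sec:Lie}
By a \emph{minimal Lie algebra} we mean a dg Lie algebra $L=(\LL(V),d)$ over $\Q$ that is free on finitely many generators of homological degrees $1,\dots,m-1$, and such that $dV\subset [L,L]$. We recall Quillen's realization of $L$, see \cite[Part I]{Quillen}.

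The Moore complex of a simplicial Lie algebra is a dg Lie algebra under the shuffle bracket. The functor $\cN$ has a left adjoint $L\mapsto \fg(L)$, with unit $\iota\colon L\to \cN\fg(L)$. Explicitly, $\fg(L)_q$ is the free Lie algebra on symbols $\sigma^*v$, where $v$ runs through the generators of $L$ and $\sigma$ through the monotone surjections $[q]\to[|v|]$. The faces are determined by
\[
\partial_0v=\iota(dv),\qquad \partial_jv=0\quad\text{for $j>0$}.
\]
Note that the Lie algebras $\fg(L)_q$, the degeneracies, the faces $\partial_j$ for $j>0$ and the map $\iota$ do not depend on $d$. The face $\partial_0$ depends polynomially on $d$.

Let $\hat\fg(L)$ be the degreewise completion of $\fg(L)$ by bracket length. Then $\langle L\rangle:=B\hat\fg(L)$ is the rational space with Lie model $L$. The map $\iota$ identifies $H_\bullet(L)$ with $\pi_\bullet\hat\fg(L)$, and the bracket with the Samelson product, up to sign. The map \eqref{equ:ab} induces an isomorphism $\tilde H_{j+1}(\langle L\rangle)\cong V_j$, under which the reduced diagonal corresponds to the quadratic part of $d$, again up to signs.

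Finally we set
\[
\fn(L):=\fg(L)/\Gamma_s\fg(L).
\]
The map $\langle L\rangle\to B\fn(L)$ is $c$-connected. Indeed, $\Gamma_l/\Gamma_{l+1}$ is a retract of the $l$-th tensor power of a connected simplicial vector space, and hence $(l-1)$-connected.

\subsection{Surgery}\label{sec:surgery}
We use smooth surgery theory as in \cite{WallBook}. The only fundamental groups that occur are $1$ and $\Z$, so that there is no Whitehead torsion. Besides the basic properties of the surgery obstruction we need the following results.
\begin{itemize}
\item The $\pi$-$\pi$ theorem \cite[Theorem 3.3]{WallBook}: A degree one normal map to a finite Poincar\'e pair $(K,P)$ of dimension $\geq 6$ with $\pi_1P\cong\pi_1K$ is normally cobordant to a homotopy equivalence of pairs.
\item Wall realization \cite[Theorems 5.8 and 6.5]{WallBook}: Let $M\to P$ be a homotopy equivalence, with $M$ a simply connected closed manifold of dimension $m\geq 5$. Then every element of $L_{m+1}(\Z)$ is the obstruction of a normal cobordism from this map to another homotopy equivalence.
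\item Shaneson splitting \cite{Shaneson}: The sequence
\begin{equation}\label{equ:Shaneson}
0\to L_j(\Z)\xrightarrow{\times S^1} L_{j+1}(\Z[\Z])\to L_{j+1}(\Z)\to 0
\end{equation}
is exact.
\end{itemize}
We replace maps by inclusions into mapping cylinders without further mention.

\section{Integral forms of Lie models}\label{sec:integral}
\subsection{Integral bases}
\begin{defi}
Let $L$ be a minimal Lie algebra with generators $v_i$. Choose elements $\tilde v_i\in v_i+\cN_{|v_i|}\Gamma_2\fn(L)$, and let $G_q\subset\fn(L)_q$ be the subgroup generated by the $\sigma^*\tilde v_i$. We call $(\tilde v_i)$ an \emph{integral basis} if $\partial_0\tilde v_i\in G_{|v_i|-1}$ for all $i$.
\end{defi}

In this case $G$ is a simplicial subgroup of $\fn(L)$ by the simplicial identities. Each $G_q$ is a free nilpotent group with Malcev completion $\fn(L)_q$. Hence $BG\to B\fn(L)$ is a rational equivalence.

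\begin{lemma}\label{lem:realization}
Let $L$ be a minimal Lie algebra with an integral basis, and let $G$ be as above.
\begin{enumerate}
\item There is a free simplicial group $F$ with $F/\Gamma_sF\cong G$. The space $K=BF$ is equivalent to a simply connected finite complex of dimension $\leq m$.
\item There is a rational equivalence $\rho\colon K\to\langle L\rangle$ that identifies $\tilde H_\bullet(K;\Z)$ with $\bigoplus_i\Z v_i$.
\item Let $L',G',K'$ be a second set of such data. If a morphism $L\to L'$ sends $G$ into $G'$, then it is a Lie model of a map $K\to K'$.
\end{enumerate}
\end{lemma}
\begin{proof}
We build $F$ by induction on the degree, with one non-degenerate generator for each $\tilde v_i$. Suppose that the part $F'$ generated in degrees $<j$ has been built, and let $|v_i|=j$. Then $\partial_0\tilde v_i$ is a Moore cycle of $F'/\Gamma_sF'$. Lift it to an element $a\in\cN_{j-1}F'$. The cycle $\partial_0a$ lies in $\Gamma_sF'$. By Curtis' theorem it equals $\partial_0a'$ for some $a'\in \cN_{j-1}\Gamma_sF'$. We attach the new generator along the cycle $a(a')^{-1}$.

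By minimality $\partial_0\tilde v_i$ vanishes in $F/\Gamma_2F\subset \fn(L)/\Gamma_2\fn(L)$. Hence \eqref{equ:ab} shows that $\tilde H_\bullet(K;\Z)$ is free on the $v_i$. Since $K$ is simply connected, (1) follows.

Define $\rho$ as the lift of $K\to BG\to B\fn(L)$ to $\langle L\rangle$. The maps $K\to BG$ and $\langle L\rangle\to B\fn(L)$ are $c$-connected. Hence $\rho$ is an isomorphism on rational homology in degrees $<c$, and in the remaining degrees both sides vanish. The description of $\rho_*$ follows from the naturality of \eqref{equ:ab}.

For (3), lift $K\to BG\to BG'$ to $K'$. The two resulting maps $K\to \langle L'\rangle$ become homotopic in $B\fn(L')$, and are hence homotopic.
\end{proof}

\subsection{A normal form}
We say that a minimal Lie algebra $L$ is in \emph{normal form} if its generators are $x_1,y_1,\dots,x_r,y_r,\mu$, with $|x_i|+|y_i|=m-2$, $|\mu|=m-1$ and
\[
d\mu=\omega:=\sum_i[x_i,y_i].
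\]
We say that the normal form is \emph{split} if the ideals $(x,\mu)$ and $(y,\mu)$ are closed under $d$. Here $x$ stands for all the $x_i$, and $y$ for all the $y_i$.

The first part of the following lemma is due to Stasheff \cite{Stasheff}. We include the argument because we need its split version.

\begin{lemma}\label{lem:normal form}
\begin{enumerate}
\item A simply connected closed $m$-manifold of signature zero has a Lie model in normal form.
\item A rational splitting $X\leftarrow P\to Y$ of $S^{m+1}$ has a Lie model
\[
L/(y,\mu)\leftarrow L\to L/(x,\mu)
\]
with $L$ in split normal form.
\end{enumerate}
\end{lemma}
\begin{proof}
We start with (2). Let $L_X\leftarrow L\to L_Y$ be a model consisting of minimal Lie algebras, and let $\mu$ be the top generator of $L$. The subspaces $\tilde H^\bullet(X)$ and $\tilde H^\bullet(Y)$ of $H^\bullet(P)$ are complementary in degrees $0<j<m$. They are isotropic since $H^m(X)=H^m(Y)=0$. We may hence choose the other generators $x_i,y_i$ such that the quadratic part of $d\mu$ is $\omega$, and such that modulo brackets the map $L\to L_X\times L_Y$ is given by
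\[
x_i\mapsto(\bar x_i,0),\qquad y_i\mapsto (0,\bar y_i),\qquad \mu\mapsto 0,
\]
with free generators $\bar x_i$ of $L_X$ and $\bar y_i$ of $L_Y$. This map is surjective on indecomposables, hence surjective, hence surjective on commutator subalgebras. After changing the generators by brackets, the three formulas thus hold exactly. The two kernels are then $(y,\mu)$ and $(x,\mu)$. In particular, $d\mu$ is a combination of brackets that contain both some $x_i$ and some $y_j$.

Suppose that $d\mu-\omega\neq0$, and let $l\geq 3$ be the smallest bracket length that occurs in it. By the Jacobi identity the part of length $l$ can be written as
\[
\sum_i\left([a_i,y_i]+[x_i,b_i]\right),
\]
with $a_i\in (x)$ and $b_i\in(y)$ of length $l-1$. Replace $x_i$ by $x_i+a_i$ and $y_i$ by $y_i+b_i$. This does not change the two ideals. In the new generators $d\mu-\omega$ has only terms of length $>l$, since $2l-2>l$. The process ends for degree reasons.

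For (1), note that a unimodular symmetric form of signature zero is hyperbolic over $\Q$, and so is every non-degenerate skew form. Hence the quadratic part of $d\mu$ can again be taken to be $\omega$. We then apply the previous paragraph, ignoring the ideals.
\end{proof}

\subsection{Degeneration to a connected sum}
Let $L$ be in normal form. For $v$ one of the $x_i$ or $y_i$, let $d_lv$ be the part of $dv$ of bracket length $l$. We define $L^t$ to be the same graded Lie algebra, with differential
\[
d^tv=\sum_{l\geq 2}t^{l-1}d_lv,\qquad d^t\mu=\omega.
\]
For $t\neq 0$ the formulas $v\mapsto tv$ and $\mu\mapsto t^2\mu$ define an isomorphism $L\cong L^t$, which preserves the ideals $(x,\mu)$ and $(y,\mu)$. As noted in Section \ref{sec:Lie}, the simplicial Lie algebras $\fn(L^t)$ differ only in the zeroth face map. We denote it by $\partial_0^t$. It is polynomial in $t$.

Let $\fk_q\subset\fn(L^t)_q$ be the span of those brackets of the elements $\sigma^*x_i$ and $\sigma^*y_j$ in which both kinds of letters occur.

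\begin{prop}\label{prop:family}
There is an element $b\in\cN_{m-1}\fk$ such that $(x_i,y_i,\mu+b)$ is an integral basis of $L^t$ for sufficiently divisible $t$. The associated complexes $P_t$ of Lemma \ref{lem:realization} are Poincar\'e complexes of dimension $m$, and we may take
\[
P_0\simeq \#_{i=1}^r\, S^{|x_i|+1}\times S^{|y_i|+1}.
\]
\end{prop}
\begin{proof}
First let $t=0$. Let $F_x$ and $F_y$ be the free simplicial groups on the $x_i$ and on the $y_i$, with all faces of the generators trivial. Then $B(F_x*F_y)$ is a wedge of spheres. Let $\fn'\subset\fn(L^0)$ be the simplicial subalgebra generated by the $x_i$ and $y_i$. For a suitable choice of signs, the natural map $F_x*F_y\to \fn'$ sends the sum of Samelson products
\[
\sum_i\pm\langle x_i,y_i\rangle\in\pi_{m-2}(F_x*F_y)
\]
to the class of $\iota\omega$. This sum vanishes in $\pi_{m-2}(F_x\times F_y)$. It is hence represented by a Moore cycle $w$ in the kernel of the surjection $F_x*F_y\to F_x\times F_y$. The image $\bar w$ of $w$ in $\fn'$ lies in $\fk$, and so does $\iota\omega$. Since $\fk$ is a direct summand of the simplicial vector space $\fn'$, there is an element $b\in \cN_{m-1}\fk$ such that
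\[
\bar w=\iota\omega+\partial_0^0b.
\]

Now let $t$ vary, keeping $b$ fixed. The groups $G_q$ generated by the degeneracies of $x_i$, $y_i$ and $\mu+b$ do not depend on $t$. The elements
\[
\partial_0^tx_i,\qquad \partial_0^ty_i,\qquad \partial_0^t(\mu+b)=\iota\omega+\partial_0^tb
\]
are polynomials in $t$. Their values at $t=0$ are $0$, $0$ and $\bar w$, and all of these lie in $G$. The first statement hence follows from Lemma \ref{lem:divisible}.

By Lemma \ref{lem:realization} the group $\tilde H_\bullet(P_t;\Z)$ is free on $x_i,y_i,\mu$, and
\begin{equation}\label{equ:diagonal}
\bar\Delta\mu=\sum_i\left(\pm x_i\otimes y_i\pm y_i\otimes x_i\right),
\end{equation}
with signs independent of $t$. Thus the cap product with $\mu$ is an isomorphism over $\Z$. As $P_t$ is simply connected, it is a Poincar\'e complex.

Finally, for $t=0$ we may take the group $F$ of Lemma \ref{lem:realization} to be $F_x*F_y$ with one generator attached along $w$. Then $P_0$ is a wedge of spheres with one cell attached along a signed sum of Whitehead products. The signs can be removed by reflections, and we obtain the stated connected sum.
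\end{proof}

From now on we identify the integral homology groups of all the $P_t$, using the basis $x_i,y_i,\mu$.

\section{The proof of Theorems \ref{thm:main} and \ref{thm:splitting}}\label{sec:proof main}
\subsection{Realizing a rational splitting}
\begin{proof}[Proof of Theorem \ref{thm:splitting}]
Choose a model $L$ in split normal form by Lemma \ref{lem:normal form}, and choose $t\neq 0$ as in Proposition \ref{prop:family}. The projection $L^t\to L^t/(y,\mu)$ sends the $y_i$ and $\mu+b$ to zero. Hence the $x_i$ form an integral basis of the quotient, and Lemma \ref{lem:realization}(3) applies. The same holds for $L^t/(x,\mu)$. We obtain a diagram of simply connected finite complexes
\[
K_X\leftarrow P_t\to K_Y
\]
that is rationally equivalent to the given one. On reduced integral homology the two maps are the projections onto $\bigoplus\Z x_i$ and $\bigoplus\Z y_i$.

It follows that $H_{\bullet+1}(K_X,P_t;\Z)$ is identified by the boundary map with the span of the $y_i$ and $\mu$. By \eqref{equ:diagonal}, the cap product with the class corresponding to $\mu$ sends $1\in H^0(K_X;\Z)$ to $\mu$, and the dual of $x_i$ to $\pm y_i$. Hence $(K_X,P_t)$ is a Poincar\'e pair of dimension $m+1$, and likewise for $(K_Y,P_t)$. The double mapping cylinder $T=K_X\cup_{P_t}K_Y$ is simply connected and has the integral homology of $S^{m+1}$.

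The remainder is the standard proof of Browder's splitting theorem \cite{Browder1}. Choose a homotopy equivalence $h\colon S^{m+1}\to T$. We regard it as a normal map with respect to the trivial bundle, and make it transverse to the bicollared subspace $P_t$. By the $\pi$-$\pi$ theorem the part over $(K_X,P_t)$ is normally cobordant to a homotopy equivalence of pairs. We extend this to a normal cobordism of $h$. The obstruction to surgery on the part over $K_Y$, relative to the boundary, lies in $L_{m+1}(\Z)$. It equals the obstruction of $h$ and is hence zero.

We obtain a homotopy sphere $N\cup_MN'$ such that $N\leftarrow M\to N'$ is equivalent to $K_X\leftarrow P_t\to K_Y$. Taking the connected sum with the inverse homotopy sphere in the interior of $N'$ makes the sphere standard, and does not change the homotopy type of the diagram.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hypersurface}]
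Given a hypersurface, take for $A$ and $D$ the cohomology algebras of its two sides in $S^{m+1}$. Conversely, the Sullivan realization of $A\to H\leftarrow D$, with zero differentials, is a rational splitting, and Theorem \ref{thm:splitting} applies.
\end{proof}

\subsection{The trivial splitting}
The following square-zero extension is known as a model for the boundary of a thickening of high codimension \cite{Lambrechts,LambrechtsStanley}. We use it to define the boundary in every codimension $\geq 3$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $k\leq 2$, then $X$ is rationally a possibly empty wedge of 2-spheres, and the statement is clear. So assume $k\geq 3$, and set $m=n-1\geq k+2$.

The space $X$ has a finite dimensional dg commutative model $A$ with $A^0=\Q$, $A^1=0$ and $A^{>k}=0$. To obtain it, divide the Sullivan minimal model by its part of degree $>k$ and by a complement of the cocycles in degree $k$. Let $A^\vee[-m]$ be the dual dg $A$-module, shifted so that the dual of $A^j$ has degree $m-j$. It is concentrated in degrees $\geq m-k\geq 2$. Consider the square-zero extension
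\[
B=A\ltimes A^\vee[-m]
\]
and its dg subalgebra
\[
D=\Q\oplus\{f\in A^\vee[-m]\mid f(1)=0\}.
\]
Then $H(B)=H(A)\ltimes H(A)^\vee[-m]$ is a Poincar\'e duality algebra of dimension $m$ with $H^1(B)=0$. The algebras $A$ and $D$ vanish in degrees $\geq m-1$, and $H^j(B)=H^j(A)\oplus H^j(D)$ for $0<j<m$. Hence the Sullivan realization of $A\to B\leftarrow D$ is a rational splitting of $S^n$. Theorem \ref{thm:splitting} produces the manifold $N\subset S^n$. It misses a point, and hence lies in $\R^n$.

Finally, $N$ and $\partial N$ are simply connected, $n\geq 6$, and $H_\bullet(N;\Z)$ is free and concentrated in degrees $\leq k$. By \cite{Smale}, $N$ has a handle decomposition with handles of index $\leq k$. It hence has a polyhedral spine of dimension $\leq k$.
\end{proof}

\section{Closed manifolds in codimension two and proof of Theorem \ref{thm:codim 2}}\label{sec:codim 2}
A closed oriented submanifold of codimension two in Euclidean space has trivial normal bundle, and hence signature zero. For the converse, let $L$ be a model in normal form of a simply connected closed $m$-manifold of signature zero, and let $P_t$ be the family of Proposition \ref{prop:family}. We will show that for sufficiently divisible $t$ the complex $P_t$ is homotopy equivalent to a smooth closed submanifold of $\R^{m+2}$.

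As in Browder's approach to embeddings \cite{Browder1,Browder2}, we first construct a homotopy theoretic complement and then apply surgery. We will use the complement of $P_0$ for all $t$, and deform only the map from the boundary into it.

\subsection{Deforming maps}
\begin{lemma}\label{lem:deform}
Let $Z$ be a simply connected space of finite type, and suppose that $q\colon \tilde H_\bullet(Z)\to\pi_\bullet(Z)\otimes\Q$ is a left inverse of the Hurewicz map. Let $f_0\colon P_0\to Z$ be a map. Then for sufficiently divisible $t$ there is a map $f_t\colon P_t\to Z$ such that $q\circ (f_t)_*=q\circ (f_0)_*$.
\end{lemma}
\begin{proof}
Write $Z\simeq BF_Z$, with $F_Z$ free and finitely generated in each degree. Let $G_Z=F_Z/\Gamma_sF_Z$, and let $\fh$ be its degreewise Malcev completion. Represent $f_0$ by a homomorphism of free simplicial groups. This induces a map $\fn(L^0)\to\fh$ that sends the integral basis into $G_Z$. Let $\varphi_0\colon L^0\to\cN\fh$ be the adjoint morphism of dg Lie algebras.

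Choose a projection of the complex $\cN(\fh/\Gamma_2\fh)$ onto its homology $\tilde H_{\bullet+1}(Z)$, and consider the composition
\[
\bar q\colon \cN\fh\to\cN(\fh/\Gamma_2\fh)\to \tilde H_{\bullet+1}(Z)\xrightarrow{q}\pi_{\bullet+1}(Z)\otimes \Q.
\]
This is a surjective chain map that vanishes on brackets. By Curtis' theorem it is an isomorphism on homology in degrees $\leq c$. Hence $\ker\bar q$ is acyclic in degrees $\leq m$.

We construct morphisms $\varphi_t\colon L^t\to\cN\fh$ that are given on generators by
\[
\varphi_t(v)=\varphi_0(v)+t\beta_v(t),\qquad \beta_v\in(\ker\bar q)[t].
\]
Suppose this has been done in degrees $<|v|$. Then $z(t)=\varphi_t(d^tv)$ is defined. It is a polynomial whose coefficients are cycles. They lie in $\ker\bar q$, because $d^tv$ is a sum of brackets. Furthermore $z(0)=\partial_0\varphi_0(v)$. By acyclicity we may choose $\beta_v$ such that $t\,\partial_0\beta_v(t)=z(t)-z(0)$, which completes the induction.

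The adjoint maps $\fn(L^t)\to \fh$ are polynomial in $t$. By Lemma \ref{lem:divisible} they send the integral basis into $G_Z$ for sufficiently divisible $t$. We obtain a map $P_t\to BG_Z$, and define $f_t$ as its lift to $Z$. By the naturality of \eqref{equ:ab} we have $q((f_t)_*v)=\bar q\varphi_t(v)=\bar q\varphi_0(v)$ for each generator $v$.
\end{proof}

\subsection{The complement}
Embed the connected sum $P_0$ in $S^{m+1}\subset S^{m+2}$ in the standard way, so that its two sides in $S^{m+1}$ are equivalent to wedges of spheres. Let $C$ be the complement of an open tubular neighborhood of $P_0$ in $S^{m+2}$, and let $j_0\colon P_0\times S^1\to C$ be the inclusion of the boundary. The space $C$ is equivalent to the unreduced suspension of $S^{m+1}\setminus P_0$. It is hence a wedge of a circle and of spheres of dimensions between $3$ and $m-1$. The circle is represented by a meridian $\ell$.

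The restriction of $j_0$ to $P_0\times\{1\}$ is null-homotopic, as we may take it to land in the upper hemisphere. Hence $j_0$ is adjoint to a map from $P_0$ to the component of $\ell$ in $\Omega C$. This component is equivalent to $\Omega\tilde C$, and the universal cover $\tilde C$ is a wedge of spheres. By compactness there is a finite wedge $W$ of spheres of dimensions between $2$ and $m-2$ such that $j_0$ factors up to homotopy as
\[
P_0\times S^1\xrightarrow{f_0\times \mathit{id}} Z\times S^1\xrightarrow{e} C'\xrightarrow{p} C,
\qquad Z=\Omega\Sigma W,\quad C'=S^1\vee\Sigma W.
\]
Here $e(\gamma,-)$ is the loop that runs through $S^1$ and then through $\gamma$, and $p$ restricts to $\ell$ on $S^1$.

By the Bott--Samelson theorem $H_\bullet(Z;\Z)$ is the tensor algebra on $\tilde H_\bullet(W;\Z)$, with primitive generators. We write $\zeta^{(l)}$ for the part of word length $l$ of a class $\zeta$. The Hurewicz map identifies $\pi_\bullet(Z)\otimes\Q$ with the primitive elements of $H_\bullet(Z)$. Choose a projection $q$ onto them that preserves the word length. Let $f_t$ be given by Lemma \ref{lem:deform}, and set
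\[
j_t=p\circ e\circ(f_t\times\mathit{id})\colon P_t\times S^1\to C.
\]

\begin{prop}\label{prop:complement}
The map $j_t$ makes $(C,P_t\times S^1)$ a Poincar\'e pair of dimension $m+2$, and $T=(P_t\times D^2)\cup_{j_t}C$ is homotopy equivalent to $S^{m+2}$.
\end{prop}
\begin{proof}
Since $q$ is the identity in word length one, the class $((f_t)_*\xi)^{(1)}$ is independent of $t$ for every $\xi\in \tilde H_\bullet(P_t;\Z)$. Together with \eqref{equ:diagonal}, this shows that the reduced diagonal of $((f_t)_*\mu)^{(2)}$ is independent of $t$. The difference $((f_t)_*\mu)^{(2)}-((f_0)_*\mu)^{(2)}$ is thus primitive. It is also annihilated by $q$, so that
\begin{equation}\label{equ:length two}
((f_t)_*\mu)^{(2)}=((f_0)_*\mu)^{(2)}.
\end{equation}

We first consider constant coefficients. For $\zeta$ of positive degree, $e_*$ sends $\zeta\times 1$ to zero, and it sends $\zeta\times[S^1]$ to the suspension of $\zeta^{(1)}$ up to sign. Hence $(j_t)_*=(j_0)_*$ on integral homology. By the Mayer--Vietoris sequence $T$ is a homology sphere, and by van Kampen's theorem it is simply connected. Thus $T\simeq S^{m+2}$. Its fundamental class gives the class
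\[
[C]\in H_{m+2}(C,P_t\times S^1;\Z)\cong H_{m+1}(P_t\times S^1;\Z)
\]
that corresponds to $\mu\times[S^1]$. Both $T$ and $(P_t\times D^2,P_t\times S^1)$ satisfy duality. By the five lemma the cap product with $[C]$ is hence an isomorphism with coefficients in $\Z$.

Next let $\Lambda=\Z[\pi_1C]=\Z[g^{\pm1}]$ and $\Lambda'=\Lambda[(g-1)^{-1}]$. The homology and cohomology of $Z\times S^1$ and of $P_t\times S^1$ with local coefficients in $\Lambda'$ vanish. For $\zeta\in H_m(Z;\Z)$, the product $\zeta\times[S^1]$ is the boundary of a unique class in $H_{m+2}(C',Z\times S^1;\Z)$. The cap product with that class is a map
\[
D_\zeta\colon H^\bullet(C';\Lambda')\cong H^\bullet(C',Z\times S^1;\Lambda')\to H_{m+2-\bullet}(C';\Lambda').
\]
It is additive in $\zeta$ and natural in $W$. Its source and target are the free $\Lambda'$-modules on the spheres of $\Sigma W$. Consider the self-map of $W$ that has degree 2 on each sphere. It acts by $2$ on the source and on the target, and by $2^l$ on $\zeta^{(l)}$. Naturality gives $2^lD_{\zeta^{(l)}}=4D_{\zeta^{(l)}}$, and hence
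\[
D_\zeta=D_{\zeta^{(2)}}.
\]
By the naturality of the cap product, the duality map of $(C,P_t\times S^1)$ with coefficients in $\Lambda'$ is $p_*D_\zeta\, p^*$ for $\zeta=(f_t)_*\mu$. By \eqref{equ:length two} it is independent of $t$. For $t=0$ it is an isomorphism, since $C$ is a manifold with boundary $P_0\times S^1$.

Finally, consider the cone of the duality map on cellular chains with coefficients in $\Lambda$. This is a finite complex of free $\Lambda$-modules. It is acyclic modulo $g-1$, so that $g-1$ acts invertibly on its homology. It is also acyclic after inverting $g-1$. Hence it is acyclic.
\end{proof}

\subsection{Proof of Theorem \ref{thm:codim 2}}
Fix a sufficiently divisible $t\neq0$. Choose a homotopy equivalence $h\colon S^{m+2}\to T$ and make it transverse to $P_t\times\{0\}$. It then decomposes into degree one normal maps
\[
\phi\times\mathit{id}\colon M\times D^2\to P_t\times D^2,\qquad \psi\colon (E,M\times S^1)\to (C,P_t\times S^1).
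\]
Any normal cobordism $U$ of $\phi$ extends to a normal cobordism of $h$ by attaching $U\times D^2$. This changes $\psi$ by gluing $U\times S^1$ to $E$.

The map $\phi\times \mathit{id}_{S^1}$ is the boundary of $\psi$, and $\pi_1(P_t\times S^1)\cong\pi_1C$. Hence its surgery obstruction vanishes. By \eqref{equ:Shaneson} so does that of $\phi$, and we may assume that $\phi$ is a homotopy equivalence.

Now $\psi$ has an obstruction in $L_{m+2}(\Z[\Z])$, relative to the boundary. Its image in $L_{m+2}(\Z)$ is the obstruction of $h$, which is zero. By \eqref{equ:Shaneson} it thus comes from an element of $L_{m+1}(\Z)$. We cancel this element by Wall realization on $M$, and then do surgery on $\psi$.

The result is a homotopy sphere $(M\times D^2)\cup E$ with $M\simeq P_t$. After a connected sum in the interior of $E$ it is the standard sphere. Hence $M$ embeds smoothly in $\R^{m+2}$. It has torsion-free homology and the Lie model $L^t\cong L$.\hfill\qed

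\section{An obstruction in codimension two and proof of Theorem \ref{thm:sharp}}\label{sec:sharp}
Let $N$ be a compact $(k+2)$-manifold with the rational homotopy type of a simply connected $k$-complex. If $H_k(N)\neq 0$, then $H^1(\partial N)\neq 0$, so that $\partial N$ carries a family of rank one local systems. Since $\partial N$ is compact, their cohomology depends algebraically on the monodromy $g$. The rational homotopy type, on the other hand, is naturally expressed in terms of $\log g$. The comparison of these two structures is familiar from the theory of cohomology jump loci \cite{DimcaPapadima,BudurWang}. We apply it to the structure constants of the twisted cup product.

\subsection{The example}
Let $S=\Q[a_1,a_2,a_3,b_1,b_2,b_3]$, with $|a_i|=4$ and $|b_i|=6$. Let $R$ be the quotient of $S$ by $\sum_ia_ib_i$ and by all elements of degree $>14$. Let $E$ be the quotient of the free $R$-module on generators $\epsilon_1,\epsilon_2,\epsilon_3$ of degree 4 by $\sum_i b_i\epsilon_i$ and by all elements of degree $>14$. There is an $R$-linear map
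\[
\theta\colon E\to R,\qquad \theta(\epsilon_i)=a_i.
\]
It is bijective in degrees 4 and 10, with $\dim R^{10}=8$. In degree 8 it is surjective, with $\dim E^8=9$.

Define a dg $R$-module
\[
Q=R\eta\oplus E,\qquad |\eta|=1,\qquad d\eta=0,\qquad d\kappa=-\theta(\kappa)\eta\quad\text{for $\kappa\in E$}.
\]
It is concentrated in degrees $1,\dots,15$. Its even cohomology is $\ker\theta$. Its odd cohomology is $(R/(a_1,a_2,a_3))\eta$, which lives in degrees 1, 7 and 13.

For $k\geq 30$ we consider the square-zero extension
\[
A=R\ltimes Q^\vee[-k-1].
\]
The second summand lives in degrees $k-14,\dots,k$. We have $A^1=0$, $A^{>k}=0$ and $H^k(A)=\Q$. Hence $A$ is a model of a simply connected finite complex $X$ of dimension $k$, see \cite{FHT}.

Suppose for a contradiction that $A$ is a model of a compact orientable manifold $N$ of dimension $\leq k+2$. After multiplying by a disk we may assume that $\dim N=k+2$. We write $M=\partial N$.

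\subsection{The cohomology of the boundary}
Choose cocycles representing the $a_i$ and $b_i$ in the Sullivan minimal model of $A$. They make $\Apl(N)$ and $\Apl(M)$ into $S$-algebras, such that $\Apl(N)\simeq A$ over $S$. Let $Q'$ be the mapping cone of $\Apl(N)\to\Apl(M)$. By Poincar\'e--Lefschetz duality, integration over a relative fundamental cycle gives an equivalence of dg $S$-modules
\begin{equation}\label{equ:duality}
Q'\simeq \Apl(N,M)[1]\simeq A^\vee[-k-1]=Q\oplus R^\vee[-k-1].
\end{equation}
In degrees $\leq 15$ we hence have $H^\bullet(N)=R$ and $H^\bullet(Q')=H^\bullet(Q)$.

The connecting map $H^j(Q)\to R^{j+1}$ vanishes for $j\leq 14$. For even $j$ this is because $R$ is evenly graded. For odd $j$ it is because the map is $S$-linear and $R^2=0$. We obtain exact sequences
\begin{equation}\label{equ:boundary}
0\to R^j\to H^j(M)\to H^j(Q)\to 0,\qquad j\leq 14.
\end{equation}
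In particular $M$ is connected and $H^1(M;\Z)\cong\Z$. After rescaling \eqref{equ:duality} we may assume that a generator maps to $\eta$, and we denote this generator by $\eta$ as well. In degrees $\leq 14$ the odd cohomology of $M$ consists of $R$-multiples of $\eta$. Furthermore,
\[
H^4(M)=R^4,\qquad \dim H^8(M)=9,\qquad H^{10}(M)=R^{10},\qquad H^5(M)=H^{11}(M)=0.
\]

We will also need some Massey products. Let $\kappa\in\ker\theta$ be homogeneous, and write $\kappa=\sum r_i\epsilon_i$ with $r_i\in S$. Then $\sum r_ia_i=f\sum a_ib_i$ for some $f\in S$. Replacing $r_i$ by $r_i-fb_i$, we may assume that $\sum r_ia_i=0$ in $S$.

\begin{lemma}\label{lem:Massey}
Represent $\eta$ by a cocycle in $\Apl(M)$, and let $u_i\in\Apl(M)$ satisfy $du_i=-a_i\eta$. Then $\sum r_iu_i$ is a cocycle, and its class maps to $\kappa\in H^\bullet(Q)$ in \eqref{equ:boundary}.
\end{lemma}
\begin{proof}
The same formula defines a class in any dg $S$-module with $H^4=H^5=0$ and a given class $\eta\in H^1$. There it is independent of all choices. Indeed, changing $\eta$ by $d\xi$ and $u_i$ by $-a_i\xi$ does not change $\sum r_iu_i$, and for fixed $\eta$ the $u_i$ are unique up to coboundaries. The class is hence preserved by the equivalence \eqref{equ:duality}. In $Q$ we may take $u_i=\epsilon_i$.
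\end{proof}

\subsection{Local coefficients}
Let $\cO$ be the local ring of $\Q[g]$ at $g=1$, and write $\delta=g-1$. Let $\cH^\bullet$ be the cohomology of $M$ with coefficients in the local system $\cO$ on which a loop $\gamma$ acts by $g^{\eta(\gamma)}$. It is a module over $R\otimes\cO$. Since $M$ has the homotopy type of a finite complex, $\cH^\bullet$ is finitely generated over $\cO$, and its formation commutes with flat extension of scalars. There is an exact sequence
\begin{equation}\label{equ:Bockstein}
\cdots\to \cH^{j-1}\to H^{j-1}(M)\to\cH^j\xrightarrow{\delta}\cH^j\to H^j(M)\to\cdots.
\end{equation}
The cohomology with coefficients in $\cO/\delta^2$ is computed by the complex $(\Apl(M)[\delta]/\delta^2,\,d+\delta\eta)$, for the appropriate sign convention.

\begin{lemma}\label{lem:twisted}
The module $\cH^j$ is free over $\cO$ for even $j\leq 14$. There are classes $e_i\in\cH^4$ that reduce to $a_i$ and satisfy $\sum_i b_ie_i=0$. The resulting maps
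\[
\Phi\colon E^j\otimes\cO\to\cH^j,\qquad \textstyle\sum r_i\epsilon_i\mapsto \sum r_ie_i,
\]
are injective for $j\leq14$, and $\cH^8$ has rank $9$.
\end{lemma}
\begin{proof}
The image of $1\in H^0(M)$ in $\cH^1$ reduces to $\eta$. Hence all $R$-multiples of $\eta$ lift, and $\cH^{j-1}\to H^{j-1}(M)$ is surjective for even $j\leq14$. By \eqref{equ:Bockstein} the module $\cH^j$ is then torsion-free, and hence free.

By Nakayama's lemma $\cH^5=\cH^{11}=0$. Thus the $a_i$ lift to classes $e_i'\in\cH^4$, and $\cH^{10}/\delta=R^{10}$. The nine classes $b_ie_j'$ therefore define a surjection from $\cO^9$ onto the free module $\cH^{10}$. This surjection splits, so that the relation $\sum b_ia_i=0$ lifts to a relation $\sum c_{ij}b_ie_j'=0$, with $(c_{ij})$ congruent to the identity matrix modulo $\delta$. We set $e_i=\sum_jc_{ij}e_j'$.

Suppose that $\Phi$ has a kernel in some even degree $j\leq 14$. Since $\cH^j$ is torsion-free, the kernel contains an element congruent to $\kappa+\delta\kappa'$ modulo $\delta^2$, with $\kappa,\kappa'\in E^j$ and $\kappa\neq 0$. Reduction modulo $\delta$ gives $\theta(\kappa)=0$. Write $\kappa=\sum r_i\epsilon_i$ with $\sum r_ia_i=0$ as above. Modulo $\delta^2$ the class $e_i$ is represented by $a_i+\delta u_i$, where $du_i=-a_i\eta$. We conclude that
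\[
\left[\textstyle\sum r_iu_i\right]+\theta(\kappa')\in H^j(M)
\]
lies in the kernel of the map $\delta\colon H^j(M)\to H^j(M;\cO/\delta^2)$. That kernel is $\eta H^{j-1}(M)$, which is zero because $\eta^2=0$. But by Lemma \ref{lem:Massey} the displayed class maps to $\kappa\neq0$ in $H^j(Q)$. This contradiction shows that $\Phi$ is injective.

Finally, the rank of $\cH^8$ is at least $\dim E^8=9$ and at most $\dim H^8(M)=9$.
\end{proof}

Let $K=\Q(g,h,l)$ be the field of rational functions in three variables. For a non-constant $u\in K$, let $K_u$ be the local system on $M$ with monodromy $u^{\eta(\gamma)}$. Extending scalars along $g\mapsto u$ gives classes $e_i(u)\in H^4(M;K_u)$. By Lemma \ref{lem:twisted} they define injections $E^j\otimes K\to H^j(M;K_u)$ for $j\leq14$, and the injection for $j=8$ is bijective. The cup products
\[
H^\bullet(M;K_u)\otimes_K H^\bullet(M;K_v)\to H^\bullet(M;K_{uv})
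\]
are associative, graded commutative and $R$-bilinear.

\begin{lemma}\label{lem:product}
There is a non-zero rational function $\alpha\in\Q(g,h)$ such that for all $i,j$
\[
e_i(g)\,e_j(h)=\alpha(g,h)\,a_ie_j(gh)+\alpha(h,g)\,a_je_i(gh).
\]
\end{lemma}
\begin{proof}
Write $e_i(g)e_j(h)=\sum_{p,q} m_{ij}^{pq}\,a_pe_q(gh)$ with $m_{ij}^{pq}\in\Q(g,h)$. Multiplying by $b_i$ and summing over $i$, we find that for each $j$
\[
\sum_{i,p,q}m_{ij}^{pq}\,b_ia_p\epsilon_q=0\quad\text{in $E^{14}\otimes K$}.
\]
The relations among the elements $b_ia_p\epsilon_q$ are spanned by the sums $\sum_i b_ia_i\epsilon_q$ and $\sum_i b_ia_p\epsilon_i$. In terms of Kronecker symbols we hence have
\[
m_{ij}^{pq}=\delta_i^p\alpha_j^q+\delta_i^q\beta_j^p
\]
for some matrices $(\alpha_j^q)$ and $(\beta_j^p)$.

The same argument applies with the roles of $i$ and $j$ exchanged. It shows in particular that $m_{ij}^{pq}=0$ if $j\notin\{p,q\}$. Given $q\neq j$, take $i=p$ to be the third index. This gives $\alpha_j^q=0$. Similarly $\beta_j^p=0$ for $p\neq j$. Thus
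\[
e_i(g)e_j(h)=\alpha_j\,a_ie_j(gh)+\beta_j\,a_je_i(gh).
\]
By symmetry the same formula holds with coefficients $\alpha_i'$ and $\beta_i'$ that depend only on $i$. We get $\alpha_j=\alpha_i'$ and $\beta_j=\beta_i'$ whenever $i\neq j$. Since there are three indices, $\alpha_j=\alpha$ and $\beta_j=\beta$ are independent of $j$. Commutativity gives $\beta(g,h)=\alpha(h,g)$.

It remains to see that the product is not zero. Let $\cO_2$ be the local ring of $\Q[g,h]$ at $(1,1)$. It is flat over $\cO$ via $g\mapsto gh$. The product $e_1(g)e_2(h)$ is already defined in the free $\cO_2$-module $\cH^8\otimes_{\cO}\cO_2$. There it is non-zero, because it reduces to $a_1a_2\neq 0$ in $H^8(M)$. Hence it remains non-zero over the field of fractions.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}
Set $\gamma(g,h)=\alpha(g,h)+\alpha(h,g)$. We expand both sides of
\[
\big(e_1(g)e_2(h)\big)e_3(l)=e_1(g)\big(e_2(h)e_3(l)\big)
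\]
using Lemma \ref{lem:product}. Both sides are combinations of the images of $a_1a_2\epsilon_3$, $a_1a_3\epsilon_2$ and $a_2a_3\epsilon_1$, which are linearly independent in $E^{12}$. Comparing the first coefficient, and then the sum of all three, we obtain
\begin{align*}
\gamma(g,h)\,\alpha(gh,l)&=\alpha(h,l)\,\alpha(g,hl),\\
\gamma(g,h)\,\gamma(gh,l)&=\gamma(h,l)\,\gamma(g,hl).
\end{align*}
The first equation shows that $\gamma\neq0$. The non-zero rational function $\lambda=\alpha/\gamma$ hence satisfies
\begin{equation}\label{equ:lambda}
\lambda(gh,l)=\lambda(h,l)\,\lambda(g,hl),\qquad \lambda(g,h)+\lambda(h,g)=1.
\end{equation}
Let $w(u)=1/\lambda(u/l,l)$, regarded as a non-zero rational function of one variable $u$ over the field $\Q(l)$. With $u=hl$, the first equation of \eqref{equ:lambda} reads $\lambda(g,u)=w(u)/w(gu)$. The second equation then gives
\[
w(gu)=w(g)+w(u).
\]
In particular $w(u^2)=2w(u)$. Comparing degrees shows that $w$ is constant, and then $w=0$. This is a contradiction, so the manifold $N$ does not exist.

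The last statement of Theorem \ref{thm:sharp} follows by passing to a regular neighborhood.\hfill\qed

\begin{rem}
The algebra $B$ from the proof of Theorem \ref{thm:main} still makes sense for $m=k+1$, and it still satisfies Poincar\'e duality. If one twists its differential by $(\log g)\eta$, one finds classes $e_i(g)=a_i+(\log g)\epsilon_i$. They multiply as in Lemma \ref{lem:product}, with
\[
\alpha(g,h)=\frac{\log h}{\log g+\log h}.
\]
Thus an algebraic model of the boundary exists in codimension two as well. It cannot be realized by a closed manifold because the logarithm is not a rational function.
\end{rem}

\end{document}
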